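\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fc}{\mathfrak c}
\newcommand{\CL}{\mathcal L}
\newcommand{\CT}{\mathcal T}
\newcommand{\CH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\CF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\UC}{\mathrm{UC}}
\newcommand{\Argmax}{\operatorname{Argmax}}

\title[Exceptional times for the KPZ fixed point]{The exact Hausdorff measure of the times when the KPZ fixed point has several maximizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

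\begin{document}

\begin{abstract}
At a fixed time, the KPZ fixed point started from decaying initial data has one maximizer. Corwin, Hammond, Hegde and Matetski showed that the random times with several maximizers have Hausdorff dimension at most $2/3$. Dauvergne proved that the times with $k=2,3,4$ maximizers have dimension $(4-k)/3$, and left open whether four maximizers ever occur.

We prove that they do not. For $k=2,3$, we show that $r^{(4-k)/3}(\log\log 1/r)^{(k-1)/3}$ is the exact Hausdorff gauge of the times with $k$ maximizers, and that the resulting measure is a constant multiple of a local time. The results hold for all initial data from which the maximum exists at every time.
\end{abstract}

\maketitle

\section{Introduction and main result}

The Kardar--Parisi--Zhang (KPZ) fixed point \cite{MQR} is the Markov process expected to describe the large-scale behaviour of a wide class of growth models. Johansson \cite{Joh} conjectured that, from narrow wedge data, its profile at a given time has a single maximizer. This was proved in \cite{CH,FQR,Pim}.

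Uniqueness can still fail at random times. Corwin, Hammond, Hegde and Matetski \cite{CHHM} showed that these times have Hausdorff dimension at most $2/3$. Dauvergne \cite{Dau} proved that the times with two, three and four maximizers have dimensions $2/3$, $1/3$ and $0$, and that five maximizers never occur. Four is the critical case. Both papers predict that it never occurs, and \cite{Dau} shows that otherwise it occurs at a dense set of times.

We prove this prediction. For two and three maximizers, we sharpen the dimension to the exact Hausdorff measure.

\subsection{The KPZ fixed point and its exceptional times}
Let $\CL$ be the directed landscape \cite{DOV}. Let $\UC$ be the set of upper semicontinuous functions $\fh_0:\R\to[-\infty,\infty)$, not identically $-\infty$, that grow at most linearly. The KPZ fixed point started from $\fh_0\in\UC$ is
\[
\fh_t(y)=\sup_{x\in\R}\{\fh_0(x)+\CL(x,0;y,t)\},\qquad t>0.
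\]
As in \cite{Dau}, we call $\fh_0$ \emph{always decaying} if, for each $t>0$, almost surely $\fh_t(y)\to-\infty$ as $|y|\to\infty$. By \cite[Corollary 3.3]{Dau}, this holds exactly when $\fh_t$ almost surely attains its maximum at all times. The class contains the initial data of \cite{CHHM}.

Let $\CT_k$ be the set of $t>0$ at which $\fh_t$ has at least $k$ maximizers. For $A>0$, let $\CT_{k,A}$ be the set of $t>0$ at which it has $k$ maximizers at mutual distance at least $A$.

\subsection{The main results on Hausdorff measure}
For small $r>0$, set
\[
\varphi_k(r)=r^{(4-k)/3}\,\bigl(\log\log (1/r)\bigr)^{(k-1)/3}.
\]
The Hausdorff measure $\CH^{\varphi_k}$ is recalled in Appendix~\ref{app}.

\begin{thm}\label{thm:main}
Let $\fh_0$ be always decaying. Almost surely, the following hold.
\begin{enumerate}
\item[(a)] $\CT_4=\emptyset$.
\item[(b)] $\CH^{\varphi_k}(\CT_{k,A}\cap[a,b])<\infty$ for $k\in\{2,3\}$, all $A>0$ and all $0<a<b$.
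\item[(c)] $\CH^{\varphi_k}(\CT_k\cap[a,b])=\infty$ for $k\in\{2,3\}$ and all $0<a<b$.
\end{enumerate}
\end{thm}

Thus $\CH^{\varphi_k}$ is nonzero and $\sigma$-finite on $\CT_k\cap[a,b]$. Every gauge of smaller order gives this set measure zero, and for every gauge of larger order it is not $\sigma$-finite. In particular $\CT_2$ has zero $\frac23$-dimensional Hausdorff measure. Since $\CT_3$ is $\CH^{\varphi_2}$-null, the theorem also holds for the times with exactly $k$ maximizers.

The second theorem identifies the measure. It concerns local maxima, so no decay is needed. Fix disjoint nondegenerate compact intervals $J_1,\dots,J_k$, and put
\[
m_i(t)=\max_{J_i}\fh_t,\qquad g(t)=(m_i(t)-m_k(t))_{i<k}.
\]
Let $U$ be the open set of $t>0$ at which, for every $i$, the maximum $m_i(t)$ is not attained at an endpoint of $J_i$.

\begin{thm}\label{thm:local}
There are universal constants $\fc_2,\fc_3\in(0,\infty)$ with the following property. Let $\fh_0\in\UC$. Almost surely, for every compact interval $I\subset U$ with rational endpoints: if $k=4$, then $g$ has no zero in $I$; and if $k\in\{2,3\}$, then
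\begin{equation}\label{eq:regular}
\CH^{\varphi_k}\bigl(I\cap g^{-1}(0)\bigr)=\fc_k\lim_{\eps\downarrow0}\frac{\Leb\{t\in I:|g(t)|\le\eps\}}{(2\eps)^{k-1}}<\infty .
\end{equation}
\end{thm}

We call a continuous function $g:I\to\R^{k-1}$ \emph{regular on $I$} if it satisfies this conclusion. We do not determine the values of $\fc_2$ and $\fc_3$.

\subsection{Heuristics and structure}
Over a short time, $k$ separated peaks evolve almost independently. Their height differences form a process $X$ in $\R^{k-1}$ that is self-similar of index $\frac13$, and the exceptional times form a level set of $X$. Three estimates drive the proof.
\begin{enumerate}
\item[(i)] With probability at least $e^{-Cn}$, the process $X$ stays within $3n^{-1/3}$ of zero on $[0,1]$. This follows from the pigeonhole principle, because $X$ consists of differences of independent copies of one process.
\item[(ii)] The maximal height grown from a unit interval has a bounded density, uniformly in the initial profile. This follows from log-concavity of its distribution function.
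\item[(iii)] Profiles with many competing peaks are rare, jointly over many times. The number of competitors at one scale is at most a power $\theta<1$ of the number at the next larger scale, times a factor with very light tails.
\end{enumerate}
Section~\ref{sec:KPZ} recalls known facts and proves (ii). Section~\ref{sec:max} defines $X$. Section~\ref{sec:upper} uses (i) to bound the measure from above, which also excludes four maximizers. Section~\ref{sec:lower} uses (ii) and (iii) for the lower bound. Section~\ref{sec:proofs} passes to general initial data.

\subsection{Relation to earlier work}
The use of stationary Bessel initial data, and the transfer between initial conditions by absolute continuity, are due to Dauvergne \cite{Dau}. Lemma~\ref{lem:decouple} is a quantitative form of his Proposition 2.6.

The gauge $\varphi_k$ is the one that Xiao \cite{Xiao} found for level sets of Gaussian processes of index $\frac13$, and the lower bound by moments of local time follows that work. Covering at scales of unusually small oscillation is Talagrand's method \cite{Tal}; Dalang, Mueller and Xiao \cite{DMX} used it to prove polarity of points in critical dimensions. Estimates (i)--(iii) replace the Gaussian tools of those papers. Estimate (i) is in the spirit of the link between entropy and small balls \cite{KL}. The use of log-concavity in (ii) is classical for Gaussian suprema \cite{Bor,HSD}. The prototype of \eqref{eq:regular} is due to Taylor and Wendel \cite{TW}.

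\subsection{Notation}
The letters $c,C$ denote positive constants that may change from line to line. We write $d=k-1$ and $\varphi=\varphi_k$, and $|\cdot|$ is the maximum norm on $\R^d$. Brownian motions used as profiles have rate two. Quoted results are stated as propositions, with numbers referring to arXiv versions.

\section{The KPZ fixed point}\label{sec:KPZ}

\subsection{The directed landscape}
\begin{prop}[\cite{DOV}]\label{prop:DL}
The landscape $\CL(x,s;y,t)$, $s<t$, is continuous and has the following properties.
\begin{enumerate}
\item[(i)] For $s<r<t$, $\CL(x,s;y,t)=\max_z\{\CL(x,s;z,r)+\CL(z,r;y,t)\}$. Its restrictions to time intervals with disjoint interiors are independent. Its law is invariant under translations, and under scaling time, space and height by $q$, $q^{2/3}$ and $q^{1/3}$. Also, $\CL(x,0;y,1)+(x-y)^2$ has the law of a GUE Tracy--Widom variable $\chi$.
\item[(ii)] \emph{(Corollary 10.7.)} There is a random $\CC\ge1$ with $\P(\CC>m)\le Ce^{-cm^{3/2}}$ such that, for $0\le s<t\le2$ and all $x,y$,
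\begin{equation}\label{eq:shape}
\Bigl|\CL(x,s;y,t)+\tfrac{(x-y)^2}{t-s}\Bigr|\le\CC\,(t-s)^{1/4}(1+|x|+|y|)^{1/10}.
\end{equation}
\item[(iii)] \emph{(Theorems 1.5, 1.7, 1.8.)} Two fixed endpoints are almost surely joined by a unique geodesic, that is, a continuous path along which $\CL$ is additive. Rescaled Brownian last passage percolation (LPP) converges in law to $\CL$, locally uniformly. Jointly with this, its maximizing paths between fixed endpoints converge uniformly to the geodesics.
\end{enumerate}
\end{prop}

Write $F_{s,t}(x)=\sup_y\CL(x,s;y,t)$. By \eqref{eq:shape}, $F$ is continuous and
\begin{equation}\label{eq:F}
|F_{s,t}(x)|\le C\CC^2(t-s)^{1/4}(1+|x|)^{1/8},\qquad 0\le s<t\le2 .
\end{equation}
Likewise, for $\fh_0\in\UC$, the function $\fh_t(y)$ is jointly continuous for $t>0$, and grows at most linearly in $y$, uniformly over bounded $t$.

\begin{prop}[\cite{Joh,CQR,RRV}]\label{prop:tails}
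The variable $F_{0,1}(0)$ is a positive constant times a GOE Tracy--Widom variable. As $m\to\infty$, the Tracy--Widom law of parameter $\beta$ (one for GOE, two for GUE) gives mass $\exp(-(\frac23\beta+o(1))m^{3/2})$ to $[m,\infty)$ and mass $\exp(-(\frac1{24}\beta+o(1))m^3)$ to $(-\infty,-m]$.
\end{prop}

\subsection{Brownian and Bessel profiles}
Let $B$ be a two-sided Brownian motion in $\R^3$, independent of $\CL$. Its Euclidean norm $R$ is a two-sided Bessel-3 process.

\begin{prop}\label{prop:AC}
\emph{(i) (\cite[Theorem 1.2]{SV}.)} For $\fh_0\in\UC$ and $t>0$, the law of $\fh_t-\fh_t(0)$ on any compact interval is absolutely continuous with respect to that of Brownian motion.

\emph{(ii) (\cite[Theorem 2.15]{DSV}.)} Let $z$ be the maximizer of a Brownian motion $W$ on a compact interval $J$. The law of $W(z)-W(z+\cdot)$ on the random interval $J-z$ is absolutely continuous with respect to that of $R$ on $J-z$, with $R$ independent of $z$.
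\end{prop}

\begin{prop}[\cite{Dau}]\label{prop:Dau}
Let $\fh_0$ be always decaying. For fixed $t>0$, let $y_t$ be the almost surely unique maximizer of $\fh_t$.
\begin{enumerate}
\item[(i)] \emph{(Lemma 3.2 and Theorem 1.3.)} Almost surely, $\fh_t(y)\to-\infty$ as $|y|\to\infty$, locally uniformly in $t>0$, and $\Argmax\fh_t$ is finite for all $t>0$.
\item[(ii)] \emph{(Section 4.)} If $\fh_0=-R$, then $\fh_t(y_t+\cdot)-\fh_t(y_t)$ has the law of $-R$.
\item[(iii)] \emph{(Lemma 3.5.)} For $t,s>0$, the law of $\{(r,y-y_t):0<r\le s,\ y\in\Argmax\fh_{t+r}\}$ is absolutely continuous with respect to the law of $\{(r,y):0<r\le s,\ y\in\Argmax\fh_r\}$ under initial data $-R$.
\end{enumerate}
\end{prop}

\subsection{Two estimates on the landscape}
\begin{lem}\label{lem:decouple}
Let $D\ge1$, and let $V_1,\dots,V_q$ be nondegenerate compact intervals at mutual distance greater than $4D$. One can couple $\CL$ with independent landscapes $\CL_1,\dots,\CL_q$ so that the following holds with probability at least $1-Ce^{-cD}\sum_i(1+\Leb V_i)$. For all $i$, $x\in V_i$ and $t\in(0,2]$:
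\begin{enumerate}
\item[(i)] $\CL(x,0;y,t)=\CL_i(x,0;y,t)$ when $|x-y|\le D$;
\item[(ii)] both sides are at most $-D^2/4$ when $|x-y|\ge D$, and exceed $-D^2/4$ when $y=x$.
\end{enumerate}
In particular, $F_{0,t}(x)$ is then the same for $\CL$ and $\CL_i$.
\end{lem}

\begin{proof}
We may assume that $D$ is large. Let $V_i^+$ be the open $2D$-neighbourhood of $V_i$. In Brownian LPP, form an $i$th environment by keeping the Brownian increments whose scaled spatial position lies in $V_i^+$ and resampling all the others. These $q$ environments are independent.

Take a joint subsequential limit of the original and the new models, together with their maximizing paths between rational endpoints. By Proposition~\ref{prop:DL}(iii), we obtain $\CL$ and independent $\CL_1,\dots,\CL_q$. Moreover, $\CL$ and $\CL_i$ agree at each rational pair of endpoints for which both geodesics stay in $V_i^+$, since the two prelimiting values are then eventually equal.

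For each $i$ and each integer $z$ with $[z,z+1]\cap V_i\neq\emptyset$, require that $\CL$ and $\CL_i$, translated by $z$, satisfy \eqref{eq:shape} with $\CC\le D$. This has the stated probability, and it implies (ii). Let $x\in V_i$ and $|x-y|\le D$. A path from $(x,0)$ to $(y,t)$ that reaches distance $2D$ from $x$ loses at least $4D^2/t\ge2D^2$ in the parabolic terms of \eqref{eq:shape}. The error terms are $O(D^{11/10})$. So the geodesics stay in $V_i^+$, and (i) follows by continuity.
\end{proof}

\begin{lem}\label{lem:block}
Let $u\in[1,2]$ and $G=\max_{x\in[0,1]}F_{0,u}(x)$. There are universal constants $c_0,C>0$ such that
\[
\P(G\ge m)\le Ce^{-c_0m^{3/2}}\qquad(m\ge0),
\]
and such that, for every continuous $f$ on $[0,1]$, the variable $\max_{[0,1]}(f+F_{0,u})$ has a density bounded by $C$.
\end{lem}

\begin{proof}
The leftmost point at which $G$ is attained is independent of the landscape before time $0$. Hence, for $\eps\in(0,1]$,
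\[
F_{-\eps,u}(0)\ge G+\eps^{1/3}\chi-\eps^{-1},
\]
with $\chi$ independent of $G$. Taking $\eps=1$ and restricting to $\chi\ge0$ gives the upper tail bound, by Proposition~\ref{prop:tails}. Also,
\[
\P(G\le-m)\ge\P\bigl(F_{-\eps,u}(0)\le-2m-\eps^{-1}\bigr)-\P(\eps^{1/3}\chi\le-m).
\]
For large $m$ the right side is at least $e^{-Cm^3}-e^{-cm^3/\eps}$, where $c,C$ do not depend on $\eps$. Fixing $\eps$ small gives $\P(G\le-m)\ge e^{-C(1+m)^3}$ for all $m\ge0$.

Assume $\max f=0$, and let $\Phi$ be the distribution function of $\max(f+F_{0,u})$. Then
\[
0<\P(G\le m)\le\Phi(m)\le\P(u^{1/3}\chi\le m).
\]
In Brownian LPP, a maximum of finitely many passage values plus constants is a convex function of the Brownian motions. Gaussian measures are log-concave \cite{Bor}, so this maximum has a log-concave distribution function. The property survives the scaling limit. It also survives when the finite set of endpoints increases to a dense one. Thus $\log\Phi$ is finite and concave, so $\Phi$ is locally Lipschitz and
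\[
\Phi'(m)\le\Phi(m)\log\frac{\Phi(m)}{\Phi(m-1)}\le\P(u^{1/3}\chi\le m)\log\frac1{\P(G\le m-1)}\le C.\qedhere
\]
\end{proof}

\section{Maximum of the KPZ fixed point}\label{sec:max}

In Sections~\ref{sec:max}--\ref{sec:lower} we take $\fh_0=-R$, and set
\[
M(t)=\max\fh_t=\sup_x\{-R(x)+F_{0,t}(x)\},\qquad M(0)=0.
\]
Let $\CF_t$ be generated by $B$ and the landscape up to time $t$.

A Bessel-3 process started at $x$ reaches $y<x$ with probability $y/x$. Therefore
\begin{equation}\label{eq:escape}
\P\Bigl(\inf_{|x|\ge z}R(x)\le y\Bigr)\le Cyz^{-1/2}.
\end{equation}
Sum this bound, and the H\"older estimates for $B$, over dyadic scales. We may then enlarge $\CC$, now with $\P(\CC>m)\le Cm^{-1/2}$, so that for all $x,z$,
\begin{equation}\label{eq:Bessel}
R(x)\ge|x|^{1/3}-\CC,\qquad \|B(x)-B(z)\|\le\CC|x-z|^{2/5}(1+|x|+|z|)^{1/5}.
\end{equation}
By \eqref{eq:F} and \eqref{eq:Bessel}, $M$ is continuous on $[0,\infty)$, and for each $\eps>0$, almost surely,
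\begin{equation}\label{eq:loc}
\text{for all small $t$, the supremum defining $M(t)$ is attained only at points $|x|<\eps$.}
\end{equation}

\begin{lem}\label{lem:M}
The process $M$ has stationary increments and is self-similar of index $\frac13$. Its $\frac14$-H\"older seminorm on $[0,1]$ has all moments.
\end{lem}

\begin{proof}
The first sentence follows from Propositions~\ref{prop:DL}(i) and~\ref{prop:Dau}(ii). For $b\in\Z$, let $R_b=\min_{[b,b+1]}R$. The density of $B(b)$ is $O(|b|^{-3/2})$, so $\E e^{-R_b}\le C(1+|b|)^{-3/2}$. By Lemma~\ref{lem:block},
\[
\P(M(1)\ge m)\le Ce^{-m}\sum_b\E e^{-R_b}\le Ce^{-m}\qquad(m\ge0).
\]
Also $M(1)\ge\CL(0,0;0,1)$. So $M(1)$ has all moments, and Kolmogorov's criterion applies.
\end{proof}

\begin{lem}\label{lem:01}
An event that depends only on the germ at $t=0$ of $t\mapsto(M(t),\Argmax\fh_t)$ has probability $0$ or $1$. The same holds for finitely many independent copies.
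\end{lem}

\begin{proof}
By \eqref{eq:loc}, the event is independent of the increments of $B$ outside $[-\eps,\eps]$ together with the landscape after time $\eps$. As $\eps\downarrow0$, these generate all the randomness.
\end{proof}

Let $M_1,\dots,M_k$ be independent copies of $M$, with $k\in\{2,3,4\}$, and define
\[
X=(M_i-M_k)_{i<k}.
\]
For $k\in\{2,3\}$, define a random measure on $[0,\infty)$ by
\[
\Gamma(I)=\int_{\R^d}\CH^\varphi\bigl(I\cap X^{-1}(a)\bigr)\,da .
\]
The next two sections prove the two parts of the following statement.

\begin{thm}\label{thm:X}
There are constants $c,C>0$ such that, almost surely:
\begin{enumerate}
\item[(i)] $\Gamma([0,1])\le C$ if $k\in\{2,3\}$, and $\Leb X([0,1])=0$ if $k=4$;
\item[(ii)] $\Gamma([0,1])\ge c$ if $k\in\{2,3\}$.
\end{enumerate}
\end{thm}

\section{The upper bound on the Hausdorff measure}\label{sec:upper}

\subsection{A small ball estimate}
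\begin{lem}\label{lem:ball}
For all integers $n\ge1$, $\P\bigl(\sup_{[0,1]}|X|\le3n^{-1/3}\bigr)\ge e^{-Cn}$.
\end{lem}

\begin{proof}
By scaling, the probability equals $\P(\sup_{[0,n]}|X|\le3)$. Let $H_j$ be the $\frac14$-H\"older seminorm of $M$ on $[j-1,j]$, and let $q_j=1+\lfloor H_j^4\rfloor$. On each interval of the grid of mesh $1/q_j$ in $[j-1,j]$, the oscillation of $M$ is at most one. The \emph{record} of $M$ consists of $q_1,\dots,q_n$ and the values of $\lfloor M\rfloor$ at all the grid points. Two paths with the same record differ by at most $3$ on $[0,n]$.

By Lemma~\ref{lem:M}, there is an integer $C_0$ such that $\P(\sum_jq_j\le C_0n)\ge\frac12$. There are at most $2^{C_0n}$ sequences $(q_j)$ with this property. Consecutive recorded values differ by at most one, so there are at most $6^{C_0n}$ such records. Let $p_\omega$ denote their probabilities. By H\"older's inequality, $M_1,\dots,M_k$ have the same record with probability at least
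\[
\sum_\omega p_\omega^k\ge2^{-k}\,6^{-dC_0n}.\qedhere
\]
\end{proof}

\subsection{Separating the scales}
For $w\in(0,1)$, set $R^w(x)=0$ when $|x|\le w$, and $R^w(x)=\|B(x)-B(\pm w)\|$ when $w\le\pm x\le1/w$. Put $M^w(t)=0$ for $t\le w^3$, and
\[
M^w(t)=\sup_{|x|\le1/w}\{-R^w(x)+F_{w^3,t}(x)\},\qquad w^3<t\le1 .
\]
This process uses only the increments of $B$ on $w\le|x|\le1/w$, and the landscape during $[w^3,1]$.

\begin{lem}\label{lem:approx}
We have $\P\bigl(\sup_{[0,1]}|M-M^w|>w^{1/3}\bigr)\le Cw^c$.
\end{lem}

\begin{proof}
We may assume that $w$ is small and that $\CC\le w^{-1/100}$. Let $s\le1$ and $A=\CC(1+2|x|)^{1/5}$. By \eqref{eq:shape} and \eqref{eq:Bessel},
\[
|\fh_s(x)+R(x)|\le\sup_{\Delta\ge0}\Bigl\{A(\Delta^{2/5}+s^{1/4})(1+\Delta)^{1/5}-\frac{\Delta^2}s\Bigr\}\le CA^{10/7}s^{1/4}\le C\CC^2s^{1/4}(1+|x|)^{1/3}.
\]
Now let $s\le w^3$. For $|x|\le1/w$, both this bound and $|R(x)-R^w(x)|$ are $O(w^{0.39})$. For $|x|>1/w$, we get $\fh_s(x)\le-\frac34|x|^{1/3}$. Hence $|M(s)|\le w^{1/3}$.

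For $t\in(w^3,1]$, write $M(t)=\sup_x\{\fh_{w^3}(x)+F_{w^3,t}(x)\}$. By \eqref{eq:F}, the points $|x|>1/w$ contribute at most $-\frac12w^{-1/3}$, whereas $M(t)\ge\CL(0,0;0,t)\ge-\CC$. So these points can be discarded. On the others, $|\fh_{w^3}+R^w|\le w^{1/3}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:X}(i)}
For a large integer $J$, set
\[
\delta=2^{-2J^2},\qquad r_j=2^{Jj}\delta\quad(1\le j\le J),\qquad w=2^{-J/3},\qquad n=\lfloor c'\log J\rfloor,
\]
where $c'>0$ is a small constant. Call $t$ \emph{good} if, for some $j$,
\begin{equation}\label{eq:good}
\sup_{[t,t+r_j]}|X-X(t)|\le5(r_j/n)^{1/3}.
\end{equation}

Apply Lemma~\ref{lem:approx} to each $M_i$, rescaled to $[0,r_j]$. This gives processes $X^{(j)}$ that lie within $2(wr_j)^{1/3}$ of $X$ on $[0,r_j]$, except with probability $Cw^c$. They are independent, since they use non-overlapping annuli and time intervals. If $c'$ is small, Lemma~\ref{lem:ball} gives
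\[
\P\Bigl(\sup_{[0,r_j]}|X^{(j)}|\le4(r_j/n)^{1/3}\Bigr)\ge e^{-Cn}-Cw^c\ge J^{-1/2}.
\]
By stationarity, any fixed $t$ fails to be good with probability at most $e^{-\sqrt J}+CJw^c\le Ce^{-\sqrt J}$.

Cover $[0,1]$ from the left, starting at $t=0$. If $t$ is good, use an interval $[t,t+r_j]$ satisfying \eqref{eq:good}. Otherwise use $[t,t+\delta]$. Then continue from the right endpoint, which lies in $\delta\Z$. Call this cover $\mathcal Q_J$. Its lengths add up to at most $2$, and each length $r$ satisfies $\log J\le\log\log(1/r)\le3\log J$. Define
\[
S_J(a)=\sum_{Q\in\mathcal Q_J}\varphi(\Leb Q)\,\one\{a\in X(Q)\}.
\]
An interval of the first kind, of length $r$, contributes at most $10^d\varphi(r)(r/n)^{d/3}\le Cr$ to $\int S_J$. By Cauchy--Schwarz and Lemma~\ref{lem:M}, the intervals of the second kind contribute, in expectation, at most
\[
C\delta^{-1}\varphi(\delta)\,\delta^{d/3}e^{-\sqrt J/2}\le C(\log J)\,e^{-\sqrt J/2}.
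\]
This is summable in $J$. Therefore $\limsup_J\int S_J\le C$ almost surely.

For $k\in\{2,3\}$, we have $\CH^\varphi([0,1]\cap X^{-1}(a))\le\liminf_JS_J(a)$, and Fatou's lemma gives the claim. For $k=4$, we have $\varphi(r)=\log\log(1/r)$, so $S_J\ge\log J$ on $X([0,1])$. This set therefore has measure zero.\qed

\section{The lower bound on the Hausdorff measure}\label{sec:lower}

In this section $d\in\{1,2\}$. We bound the joint density of the increments of $M$, and then the moments of the local time of $X$. Lemma~\ref{lem:block} gives a density bound for each spatial block, so the main task is to control how many blocks compete for the maximum.

\subsection{Flatness}
With $c_0$ from Lemma~\ref{lem:block}, set
\[
\alpha=16^{-2/3},\qquad \eta=\min\{\tfrac18,\tfrac14c_0(\alpha/2)^{3/2}\},\qquad\gamma=\eta/4,\qquad\theta=(1+2\eta)^{-1}.
\]
Fix $\beta\ge1$ with $c_0(\beta/2)^{3/2}\ge20$, and then an integer $K\ge(2\beta/\alpha)^3$.

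For $\sigma>0$, a \emph{$\sigma$-block} is an interval $\sigma^{2/3}[b,b+1]$ with $b\in\Z$. Let $a_1\ge a_2\ge\cdots$ be the maxima of $\fh_\tau$ over the $\sigma$-blocks, with ties ordered from left to right. The block with maximum $a_\rho$ has \emph{rank} $\rho$. Call an integer $r\ge1$ \emph{flat} if
\begin{equation}\label{eq:flat}
a_r\ge\max\bigl\{a_{\lceil\sqrt r\rceil}-\beta\sigma^{1/3}(\log r)^{2/3},\ a_1-\sigma^{1/3}r^\gamma\bigr\}.
\end{equation}
Let $N(\sigma,\tau)\ge1$ be the supremum of the flat integers.

If $r\ge8$ is flat, some point at distance at least $\sigma^{2/3}r/4$ from the maximizer has height within $\sigma^{1/3}r^\gamma$ of the maximum. Proposition~\ref{prop:Dau}(ii) and \eqref{eq:escape}, summed over dyadic ranges of $r$, give $\P(N(\sigma,\tau)\ge r)\le Cr^{\gamma-1/2}$. Hence
\begin{equation}\label{eq:Nmoment}
\E N(\sigma,\tau)^{1/4}\le C.
\end{equation}

In the next two lemmas, $\tau\ge0$ and $\tau'\in[\tau+\sigma,\tau+2\sigma]$, and we write $N=N(\sigma,\tau)$. In their proofs we condition on $\CF_\tau$ and scale to $\sigma=1$. Let $x_\rho$ maximize $\fh_\tau$ over the block of rank $\rho$, and let $G_\rho$ be the maximum of $F_{\tau,\tau'}$ over this block.

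We will use the following sampling estimate. Let $D\ge1$, $y\ge0$ and $p=\P(\chi\ge y)$. By taking residue classes, the blocks split into at most $7D$ families, each with mutual distances greater than $4D$. One family contains at least $q/(7D)$ of the top $q$ blocks. Apply Lemma~\ref{lem:decouple} and Chernoff's bound to the variables $\CL(x_\rho,\tau;x_\rho,\tau')$ for these blocks. Except with probability $Cqe^{-cD}+e^{-cpq/D}$,
\begin{equation}\label{eq:sample}
\fh_{\tau'}\ge a_q+y\quad\text{at $pq/(14D)$ or more points at mutual distance greater than $4D$.}
\end{equation}

\begin{lem}\label{lem:contract}
For $x\ge N^\theta$, we have $\P\bigl(N(\sigma/K,\tau')\ge x\mid\CF_\tau\bigr)\le Ce^{-x^c}$.
\end{lem}

\begin{proof}
Let $a'_1\ge a'_2\ge\cdots$ be the maxima of $\fh_{\tau'}$ over the $K^{-1}$-blocks. Let $r\ge N^\theta$ be an integer larger than a universal constant. It suffices to show that $r$ is flat for $(K^{-1},\tau')$ with probability at most $C\exp(-r^{\gamma/2})$. Call events of this probability \emph{negligible}. Put $\lambda=(\log r)^{2/3}$ and $D=r^\gamma$.

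\emph{Step 1: a level that the $r$th block must reach.}
By Proposition~\ref{prop:tails}, $\P(\chi\ge\alpha\lambda)\ge cr^{-1/8}$. Apply \eqref{eq:sample} with $(q,y)=(\lceil r^{3/4}\rceil,\alpha\lambda)$ and with $(q,y)=(\lceil r^{1/2+\eta}\rceil,0)$. In both cases $pq/(14D)\ge\lceil\sqrt r\rceil$. Use also the lower tail of $\CL(x_1,\tau;x_1,\tau')$. Outside a negligible event,
\[
a'_{\lceil\sqrt r\rceil}\ge\max\{a_{\lceil r^{3/4}\rceil}+\alpha\lambda,\ a_{\lceil r^{1/2+\eta}\rceil}\},\qquad a'_1\ge a_1-r^\gamma .
\]
Since $\beta K^{-1/3}\le\alpha/2$, flatness of $r$ then forces
\[
a'_r\ge m:=\max\bigl\{a_{\lceil r^{3/4}\rceil}+\tfrac12\alpha\lambda,\ \ a_{\lceil r^{1/2+\eta}\rceil}-\tfrac12\alpha\lambda,\ \ a_1-2r^\gamma\bigr\}.
\]
The level $m$ is $\CF_\tau$-measurable.

\emph{Step 2: few blocks can reach this level.}
Call rank $\rho$ \emph{successful} if $a_\rho+G_\rho\ge m$, and let $p_\rho$ be the probability of this event. If $\rho>r^{3/4}$, then $m-a_\rho\ge\alpha\lambda/2$, so $p_\rho\le Cr^{-4\eta}$ by Lemma~\ref{lem:block}.

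If $\rho>r^{1+2\eta}$, then $\rho>N$, so $\rho$ is not flat. Also $\sqrt\rho>r^{1/2+\eta}$. Hence
\[
m-a_\rho>\min\bigl\{\beta(\log\rho)^{2/3}-\tfrac12\alpha\lambda,\ \rho^\gamma-2r^\gamma\bigr\}\ge\tfrac12\beta(\log\rho)^{2/3},
\]
and $p_\rho\le C\rho^{-20}$. Altogether, $\sum_\rho p_\rho\le\mu:=Cr^{1-2\eta}$.

Outside a negligible event, no rank above $\exp(r^{\gamma/2})$ is successful. Split the remaining blocks into at most $7D$ separated families, and apply Lemma~\ref{lem:decouple} to each. The total error is at most $C\exp(r^{\gamma/2}-cD)$, which is negligible. Within a family, the successes then coincide with independent events whose probabilities sum to at most $\mu$. More than $6\mu$ of these occur with probability at most $2^{-6\mu}$. So, outside a negligible event, at most $42D\mu$ ranks are successful.

\emph{Step 3: counting the small blocks.}
If $\fh_{\tau'}(y)\ge m$, then some $x$ in a successful block satisfies
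\[
\CL(x,\tau;y,\tau')\ge m-a_1\ge-2D>-D^2/4.
\]
By Lemma~\ref{lem:decouple}(ii), $|x-y|\le D$. Thus the number of $K^{-1}$-blocks in which $\fh_{\tau'}$ reaches $m$ is at most
\[
CK^{2/3}D^2\mu\le Cr^{1-2\eta+2\gamma}<r .
\]
So $a'_r<m$, and $r$ is not flat.
\end{proof}

Let $\kappa$ be the smallest rank whose block contains a maximizer of $\fh_\tau+F_{\tau,\tau'}$. In words, $\kappa$ is the rank of the block from which the maximum at time $\tau'$ grows.

\begin{lem}\label{lem:winner}
For every Borel set $A\subset\R$,
\[
\E\bigl[\kappa^{-2}\one\{M(\tau')\in A\}\mid\CF_\tau\bigr]\le C\sigma^{-1/3}\Leb A,\qquad\text{and}\qquad\E[\kappa^8\mid\CF_\tau]\le CN^8 .
\]
\end{lem}

\begin{proof}
On $\{\kappa=\rho\}$, the value $M(\tau')$ is the maximum of $\fh_\tau+F_{\tau,\tau'}$ over the block of rank $\rho$. That maximum has density at most $C$ by Lemma~\ref{lem:block}. Summing over $\rho$ proves the first bound.

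Now let $\rho>N$ be large. Use \eqref{eq:sample} with $q=\lceil\sqrt\rho\rceil$, $y=0$ and $D=\rho^\gamma$, together with the lower tail of $\CL(x_1,\tau;x_1,\tau')$. Except with probability $Ce^{-\rho^c}$,
\[
M(\tau')\ge\max\{a_{\lceil\sqrt\rho\rceil},\ a_1-\tfrac12\rho^\gamma\}.
\]
As $\rho$ is not flat, $\kappa=\rho$ then requires $G_\rho\ge\frac12\beta(\log\rho)^{2/3}$. So $\P(\kappa=\rho\mid\CF_\tau)\le C\rho^{-20}$, which gives the second bound.
\end{proof}

\subsection{Flatness at many times}
A \emph{node} is a pair $v=(\sigma,\tau)$, where the \emph{scale} $\sigma$ is an integer power of $K$ and the \emph{time} $\tau$ lies in $\sigma\Z$. Its \emph{parent} is the node $\hat v=(K\sigma,\hat\tau)$ with $\tau-\hat\tau\in[K\sigma,2K\sigma)$. Each node has $K$ children.

\begin{lem}\label{lem:product}
Let $w\ge1$, and let $v_1,\dots,v_m$ be distinct nodes of a common scale. If their times exceed a threshold depending only on this scale and on $wm$, then
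\[
\E\prod_{j=1}^mN(v_j)^w\le(2+w)^{Cwm}.
\]
\end{lem}

\begin{proof}
Choose $g_0$ with $2wm\theta^{g_0}\le\frac14$. Choose the threshold so that the first $g_0$ ancestors of each $v_j$ have nonnegative times.

Set $\Xi(v)=N(v)$ if $N(v)\ge N(\hat v)^\theta$, and $\Xi(v)=1$ otherwise. Then $N(v)\le N(\hat v)^\theta\,\Xi(v)$. The variable $\Xi(v)$ is $\CF_\tau$-measurable. Lemma~\ref{lem:contract}, with Jensen's inequality when $z<1$, gives
\begin{equation}\label{eq:Xi}
\E[\Xi(v)^z\mid\CF_{\hat\tau}]\le(2+z)^{Cz}\qquad(z>0).
\end{equation}
Let $\mathcal A_g$ be the set of $g$th ancestors of the $v_j$, with $\mathcal A_0=\{v_1,\dots,v_m\}$. For $v\in\mathcal A_g$, let $m_v\le K^g$ count the $v_j$ descended from $v$, so that $\sum_{v\in\mathcal A_g}m_v=m$. Iterating gives
\[
\prod_jN(v_j)^w\le\prod_{v\in\mathcal A_{g_0}}N(v)^{w\theta^{g_0}m_v}\ \prod_{g<g_0}\ \prod_{v\in\mathcal A_g}\Xi(v)^{w\theta^gm_v}.
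\]
The first product on the right has $L^2$ norm at most $C$, by H\"older's inequality and \eqref{eq:Nmoment}.

Split each $\mathcal A_g$ into $2K$ classes according to $\tau/\sigma$ modulo $2K$. Within a class the intervals $[\hat\tau,\tau]$ are disjoint, so \eqref{eq:Xi} can be applied successively. Use H\"older's inequality with exponent $2$ for the first product and exponent $2^{g+3}K$ for each class of $\mathcal A_g$. The reciprocals of the exponents sum to at most one. The expectation is therefore at most
\[
C\prod_{g<g_0}\prod_{v\in\mathcal A_g}\bigl((2+w)(8K)^{g+1}\bigr)^{Cw\theta^gm_v}\le(2+w)^{Cwm},
\]
because $\sum_g(g+1)\theta^g<\infty$.
\end{proof}

\subsection{A bound on the joint density}
\begin{lem}\label{lem:density}
Let $0\le t_0<\dots<t_n$ and $s_j=t_j-t_{j-1}$. For all $\eps,\varsigma>0$,
\[
\P\bigl(|X(t_j)-X(t_{j-1})|\le\eps\text{ for all }j\bigr)\le(C\eps^d)^n\prod_{j=1}^ns_j^{-d/3}\bigl(1+|\log(s_j/\varsigma)|\bigr)^C .
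\]
\end{lem}

\begin{proof}
By stationarity, we may shift all the times by as much as Lemma~\ref{lem:product} will require. Let $\sigma_j$ be the largest power of $K$ with $2\sigma_j\le s_j$. Choose $\tau_j\in\sigma_j\Z$ with $t_j-\tau_j\in[\sigma_j,2\sigma_j)$, so that $t_{j-1}<\tau_j<t_j$. Let $N_j=N(\sigma_j,\tau_j)$, and let $\kappa_j$ be the rank in Lemma~\ref{lem:winner} for $(\sigma_j,\tau_j,t_j)$. Set $W=\prod_j\kappa_j^2$, and let $\Delta\in\R^n$ be the vector of increments $M(t_j)-M(t_{j-1})$.

Successive conditioning in Lemma~\ref{lem:winner} gives
\[
\E[W^{-1}\one\{\Delta\in A\}]\le\Lambda\Leb A,\qquad\Lambda:=C^n\prod_js_j^{-1/3},
\]
for rectangles $A$, and hence for all Borel sets. So $\Delta$ has a density $p$, and $p(\Delta)\E[W^{-1}\mid\Delta]\le\Lambda$. By Jensen's inequality, $p(\Delta)^d\le\Lambda^d\,\E[W^d\mid\Delta]$. Since $W\ge1$ and $d\le2$,
\begin{equation}\label{eq:Lk}
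\int p^k=\E[p(\Delta)^d]\le\Lambda^d\,\E W^2 .
\end{equation}

Cauchy--Schwarz and successive conditioning in Lemma~\ref{lem:winner} give
\[
(\E W^2)^2\le\E\prod_j(\kappa_j/N_j)^8\cdot\E\prod_jN_j^8\le C^n\,\E\prod_jN_j^8 .
\]
Let $n_i$ count the $j$ with $\sigma_j=K^i$. Apply H\"older's inequality over the nonempty classes, with exponents $n/n_i$, and then Lemma~\ref{lem:product} with $w=8n/n_i$. This gives
\[
\E\prod_jN_j^8\le C^n\exp\Bigl(C\sum_in_i\log\frac n{n_i}\Bigr).
\]
For any probability vector $\pi$, we have $\sum_in_i\log(n/n_i)\le\sum_in_i\log(1/\pi_i)$. Take $\pi_i$ proportional to $(1+|i-\log_K\varsigma|)^{-2}$. We obtain
\[
\E W^2\le C^n\prod_j\bigl(1+|\log(s_j/\varsigma)|\bigr)^C.
\]

Finally, the increments of $X$ have density $\int p(m)\prod_{i<k}p(m+z_i)\,dm$ at $(z_i)_{i<k}\in(\R^n)^d$. By H\"older's inequality this is at most $\int p^k$, so \eqref{eq:Lk} completes the proof.
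\end{proof}

\subsection{Proof of Theorem~\ref{thm:X}(ii)}
Define
\[
\ell(a,I)=\liminf_{\eps\downarrow0}\,(2\eps)^{-d}\Leb\{s\in I:|X(s)-a|\le\eps\}.
\]
Fix $t\in(0,1)$, and let $I_r=[t-r,t+r]\cap[0,\infty)$. To bound the $n$th moment of $\ell(X(t),I_r)$, use Fatou's lemma and write the $n$th power as an integral over $n$ times. Together with $t$, these have $(n+1)!$ possible orders. Their gaps $s_j$ sum to at most $2r$. With $\varsigma=r/n$, the indicator of this constraint is at most $e^{2n}\prod_je^{-s_j/\varsigma}$. Lemma~\ref{lem:density} therefore gives
\[
\E\,\ell(X(t),I_r)^n\le(n+1)!\,C^n\Bigl(\varsigma^{1-d/3}\int_0^\infty x^{-d/3}(1+|\log x|)^Ce^{-x}\,dx\Bigr)^n\le\bigl(Cn^{d/3}r^{1-d/3}\bigr)^n .
\]
The integral is finite because $d\le2$.

Take $n=\lceil2\log\log(1/r)\rceil$. Markov's inequality gives $\P(\ell(X(t),I_r)>C\varphi(r))\le(\log(1/r))^{-2}$ for small $r$. Apply the Borel--Cantelli lemma along $r=2^{-m}$, and then Fubini's theorem. Almost surely, for almost every $t\in[0,1]$,
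\begin{equation}\label{eq:LIL}
\ell(X(t),[0,1])<\infty\qquad\text{and}\qquad\limsup_{r\downarrow0}\frac{\ell(X(t),I_r)}{\varphi(r)}\le C.
\end{equation}

The first statement implies that the occupation measure of $X$ on $[0,1]$ is absolutely continuous \cite[Theorem 2.12]{Mat}. We can therefore disintegrate Lebesgue measure on $[0,1]$ as $\int\ell^a\,da$, with $\ell^a$ carried by $X^{-1}(a)$. By Lebesgue's differentiation theorem, for almost every $a$ we have $\ell^a(Q)=\ell(a,Q)$ for all rational intervals $Q\subset[0,1]$.

The second statement in \eqref{eq:LIL} now shows that, for almost every $a$, the measure $\ell^a$ satisfies the hypothesis of (H2) in Appendix~\ref{app}. Hence $\CH^\varphi([0,1]\cap X^{-1}(a))\ge c\,\ell^a([0,1])$. Integrating over $a$ gives $\Gamma([0,1])\ge c$.\qed

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:local}}\label{sec:proofs}

\subsection{Identifying the measure}
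\begin{lem}\label{lem:identify}
There are constants $\fc_2,\fc_3\in(0,\infty)$ such that, for $k\in\{2,3,4\}$, almost surely and for almost every $a\in\R^d$, the function $X-a$ is regular on every compact interval in $[0,\infty)$ with rational endpoints.
\end{lem}

\begin{proof}
For $k=4$, the range of $X$ is null by Theorem~\ref{thm:X}(i) and scaling.

Let $k\in\{2,3\}$. By Lemma~\ref{lem:M} and (H1), $\Gamma([t,t+r])$ has the law of $r\Gamma([0,1])$. By Theorem~\ref{thm:X}, $\Gamma$ thus has a density with values in $[c,C]$. The limit of $\Gamma([t,t+r])/r$ as $r\downarrow0$ exists almost surely for almost every $t$, and hence for $t=0$ by stationarity. By Lemma~\ref{lem:01} it is a constant $\fc_k\in[c,C]$. Stationarity then gives $\Gamma=\fc_k\Leb$.

For a Borel set $A\subset\R^d$, evaluate $\Gamma$ on $I\cap X^{-1}(A)$ to get
\[
\int_A\CH^\varphi\bigl(I\cap X^{-1}(a)\bigr)\,da=\fc_k\Leb\{t\in I:X(t)\in A\}.
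\]
Lebesgue's differentiation theorem gives \eqref{eq:regular} for $X-a$, for almost every $a$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}
\emph{Step 1: Brownian data and independent landscapes.}
Let $f$ be a random continuous function whose increments, on an interval containing all the $J_i$, are absolutely continuous with respect to Brownian motion. Let $\CL_1,\dots,\CL_k$ be independent landscapes, independent of $f$, with associated functions $F^i$. Put $n_i(t)=\max_{J_i}(f+F^i_{0,t})$.

Fix a compact interval $I\subset(0,\infty)$ with rational endpoints. Let $\mathsf E$ be the event that, for all $i$ and all $t\in I$, this maximum is not attained at an endpoint of $J_i$. We claim that, almost surely on $\mathsf E$, the function $(n_i-n_k)_{i<k}$ is regular on $I$.

The increments of Brownian motion on the different $J_i$ are independent. Given them, the differences between its maxima over the $J_i$ have a density, owing to the gaps between the intervals. By Proposition~\ref{prop:AC}(ii), it therefore suffices to treat
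\[
f(x)=b_i-R_i(x-z_i)\qquad(x\in J_i),
\]
where the $R_i$ are independent copies of $R$, the $z_i\in J_i$ are fixed, and $b$ lies outside a Lebesgue null set of $\R^k$. Build $M_i$ from $R_i$ and the landscape $\CL_i$ translated by $z_i$. By Lemma~\ref{lem:identify}, for almost every $b$, the function $(b_i+M_i-b_k-M_k)_{i<k}$ is almost surely regular on $I$.

Condition on the landscapes and on $f$ restricted to the $J_i$, and suppose that $\mathsf E$ holds. We have $n_i=b_i+M_i$ on $I$ provided that, for all $x\notin J_i$,
\[
R_i(x-z_i)>\psi_i(x):=\max_{t\in I}\{b_i+F^i_{0,t}(x)-n_i(t)\}.
\]
The function $\psi_i$ is continuous and at most $O(|x|^{1/8})$ at infinity. On $\mathsf E$, the inequality holds at the endpoints of $J_i$. So it holds for all $i$ and all $x\notin J_i$ with positive conditional probability: use the support theorem on a long bounded interval and \eqref{eq:escape} beyond it. Regularity of $(n_i-n_k)_{i<k}$ is determined by the conditioning, so the claim follows.

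\emph{Step 2: short time intervals.}
Fix $I$ as above, and let $\delta=2^{-m}$ be small. Consider the $t_0\in\delta\Z$ for which $I_{t_0}=I\cap[t_0+\delta,t_0+2\delta]$ is nonempty. For $t\in I_{t_0}$, put
\[
n_i(t)=\max_{J_i}(\fh_{t_0}+F_{t_0,t}).
\]
Rescale time by $\delta$ and apply Lemma~\ref{lem:decouple} after time $t_0$, with $D=c\delta^{-2/3}$. By Proposition~\ref{prop:AC}(i), Step 1 applies to $f=\fh_{t_0}$. Except with probability $C\exp(-c\delta^{-2/3})$, we obtain the implication
\begin{equation}\label{eq:imply}
\begin{gathered}
\text{if no $n_i(t)$ with $t\in I_{t_0}$ is attained at an endpoint of $J_i$,}\\
\text{then $(n_i-n_k)_{i<k}$ is regular on $I_{t_0}$.}
\end{gathered}
\end{equation}
There are $O(\delta^{-1})$ values of $t_0$. By the Borel--Cantelli lemma, almost surely \eqref{eq:imply} holds for all of them once $m$ is large.

\emph{Step 3: comparison with $m_i$.}
Suppose that $I\subset U$. By continuity, there is $\eps>0$ such that $\fh_t(y)<m_i(t)$ whenever $t\in I$ and $y$ is within $\eps$ of an endpoint of $J_i$. By \eqref{eq:shape} and the linear growth bound, the following holds for small $\delta$, for all $t_0$ and all $t\in I_{t_0}$. For $x,y\in J_i$, the suprema
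\[
\fh_t(y)=\sup_{x'}\{\fh_{t_0}(x')+\CL(x',t_0;y,t)\},\qquad F_{t_0,t}(x)=\sup_{y'}\CL(x,t_0;y',t)
\]
are attained with $|x'-y|<\eps$ and $|y'-x|<\eps$.

The first fact gives $m_i(t)\le n_i(t)$. The second gives $\fh_{t_0}(x)+F_{t_0,t}(x)\le\fh_t(y')\le m_i(t)$ for $x\in J_i$, with the last inequality strict if $x$ is an endpoint. Thus $n_i=m_i$ on $I_{t_0}$, and \eqref{eq:imply} shows that $g$ is regular there. Both sides of \eqref{eq:regular} are additive over adjacent intervals, so $g$ is regular on $I$.\qed

\subsection{Proof of Theorem~\ref{thm:main}}
\emph{Parts (a) and (b).}
Work on the event that Proposition~\ref{prop:Dau}(i) holds and that Theorem~\ref{thm:local} holds for all families of rational intervals. Fix $t_*>0$ and $A>0$. Surround the finitely many maximizers of $\fh_{t_*}$ by disjoint compact rational intervals of length less than $A$, each with one maximizer in its interior.

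By continuity and uniform decay, $t_*$ has a compact rational neighbourhood $I$ with two properties. For $t\in I$, all maximizers of $\fh_t$ lie in these intervals, and none of the intervals has its maximum at an endpoint.

If $t_*\in\CT_4$, four of the intervals contradict Theorem~\ref{thm:local}. This proves (a). For $k\in\{2,3\}$, at each time in $\CT_{k,A}\cap I$ some $k$ of the intervals have equal maxima. So this set has finite $\CH^\varphi$-measure by Theorem~\ref{thm:local}. Covering $[a,b]$ by finitely many such $I$ proves (b).

\emph{Part (c).}
We first find one initial condition for which $\CH^\varphi(\CT_k)>0$ with positive probability. For $b\in\R^k$, let
\[
\fh_0(x)=b_i-R_i(x-10i)\qquad\text{when }|x-10i|\le1,\ 1\le i\le k,
\]
and let $\fh_0=-\infty$ elsewhere. This function is always decaying. Apply Lemma~\ref{lem:decouple} at a small time scale $\delta$, together with \eqref{eq:loc}. We obtain an event of positive probability, not depending on $b$, on which the following holds for all $t\le\delta$: the $i$th piece of $\fh_0$ grows to maximal height $b_i+M_i(t)$, and attains it within distance $2$ of $10i$.

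On this event, $\CT_k$ contains every $t\in(0,\delta]$ with $X(t)=(b_k-b_i)_{i<k}$. Since $\Gamma([0,\delta])>0$ almost surely, Fubini's theorem gives $b$ and a realization of the $R_i$ for which $\CH^\varphi(\CT_k)>0$ with positive probability.

Now start from $-R$, and let $Z(r)=\CH^\varphi(\CT_k\cap(0,r])$. By the previous paragraph and Proposition~\ref{prop:Dau}(iii), $\P(Z(r)>0)>0$ for some $r$. By scaling and (H1), $Z(r)$ has the law of $r^{1-d/3}Z(1)$. Hence $\P(Z(r)>0)$ does not depend on $r$, and equals the probability that $Z(r)>0$ for all $r$. By Lemma~\ref{lem:01}, it equals one.

By Proposition~\ref{prop:Dau}(ii), $Z(n)$ is a sum of $n$ nonnegative terms, each with the law of $Z(1)$. If $Z(n)\le yn^{1-d/3}$, at least half of them are at most $2yn^{-d/3}$. So, for every $y>0$,
\[
\P(Z(1)\le y)=\P\bigl(Z(n)\le yn^{1-d/3}\bigr)\le2\,\P\bigl(Z(1)\le2yn^{-d/3}\bigr)\longrightarrow0\qquad(n\to\infty).
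\]
Thus $Z(r)=\infty$ almost surely, for each $r>0$. Proposition~\ref{prop:Dau}(iii) transfers this to every always decaying $\fh_0$ and every rational time interval. This proves (c).\qed

\appendix
\section{Hausdorff measure}\label{app}

For $k\in\{2,3\}$ and $E\subset\R$, let
\[
\CH^\varphi(E)=\lim_{\delta\downarrow0}\ \inf\Bigl\{\sum_i\varphi(\operatorname{diam}E_i):E\subset\bigcup_iE_i,\ \operatorname{diam}E_i<\delta\Bigr\},
\]
with $\varphi(0)=0$. This is an atomless Borel measure; see \cite[Chapter 4]{Mat}. It is a Borel function of a compact set $E$, since finite covers by open rational intervals then suffice. We use two facts.

\begin{enumerate}
\item[(H1)] For $q>0$, $\CH^\varphi(qE)=q^{1-d/3}\CH^\varphi(E)$. Indeed, $\varphi(qr)/\varphi(r)\to q^{1-d/3}$ as $r\downarrow0$.
\item[(H2)] Let $\nu$ be a finite measure carried by a Borel set $E$. Suppose that, for $\nu$-almost every $t$,
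\[
\limsup_{r\downarrow0}\frac{\nu([t-r,t+r])}{\varphi(r)}\le C.
\]
Then $\CH^\varphi(E)\ge\nu(E)/(2C)$.
\end{enumerate}
To prove (H2), let $E_\delta$ be the set of $t\in E$ at which the ratio is at most $2C$ for all $r<\delta$. A set of diameter $r<\delta$ that meets $E_\delta$ has $\nu$-measure at most $2C\varphi(r)$. So $\nu(E_\delta)\le2C\,\CH^\varphi(E)$, and we let $\delta\downarrow0$.

\end{document}
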